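\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\RT}{\mathbf{R}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ch}{\mathfrak{c}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Schatten class commutators with arbitrary weights]{Schatten class commutators with\\ two arbitrary matrix weights}
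\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Schatten class membership of commutators with the Hilbert and Riesz transforms between two arbitrary matrix weighted spaces. The criterion is a sequence of Muckenhoupt type constants that depend only on the size of the kernel. It holds on every $L^p$, $1<p<\infty$, for approximation numbers in every Lorentz class $\ell^{q,r}$ with $1<q<\infty$, and it involves no A${}_p$, doubling, bump or testing hypothesis. The method also applies to arbitrary measures, and for the two weight Hilbert transform it gives the full range $0<q<\infty$. As consequences we describe, for every inner function, the Schatten class embeddings of the model space ($q>0$) and its Schatten class truncated Toeplitz operators ($q>1$).
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

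Let $1<p<\infty$ and let $W$ be an $m\times m$ matrix weight on $\R^d$, by which we mean only a measurable function that is positive definite a.e. The space $L^p(W)$ is normed by $\|W^{1/p}f\|_{L^p}$. Given two matrix weights $U,V$ and a measurable $m\times m$ symbol $B$, set
\begin{equation}\label{kdef}
k(x,y)=V^{\frac1p}(x)\,(B(x)-B(y))\,U^{-\frac1p}(y).
\end{equation}
For a Calder\'on--Zygmund operator (CZO) $T$, we write $[M_B,T]$ for the commutator of multiplication by $B$ with $T\otimes\mathbf I_m$. We denote by $\RT=(R_1,\dots,R_d)$ the vector of Riesz transforms, which is the Hilbert transform if $d=1$.

Continuing the work in \cite{Bl,HLW}, Isralowitz, Pott and Treil \cite{IPT} proved that for all weights
\begin{equation}\label{IPTLower}
\sup_Q\Big(\fint_Q\Big(\fint_Q\|k(x,y)\|^{p'}dy\Big)^{\frac p{p'}}dx\Big)^{\frac1p}\lesssim\|[M_B,\RT]\|_{L^p(U)\to L^p(V)},
\end{equation}
where $Q$ runs over cubes. They obtained the converse for matrix A${}_p$ weights (see also \cite{LLSW}), while for general weights their sufficient condition carries an Orlicz bump. Such a gap is typical of two weight problems. For the Hilbert transform itself even the Poisson A${}_2$ condition is not sufficient \cite{Na}, and the characterization of \cite{LSSU,La,Hy} requires testing conditions, which depend on the cancellation of the kernel.

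We show here that the gap closes in the Schatten classes: for arbitrary weights, a condition of Muckenhoupt type is both necessary and sufficient.

For a bounded operator $T$ let $s_n(T)=\inf\{\|T-L\|:\rank L<n\}$, $n\ge1$. On Hilbert spaces these are the singular numbers. For a nonincreasing sequence put $\|x\|_{q,r}=\|(n^{1/q-1/r}x_n)\|_{\ell^r}$. Let $\|T\|_{\Sch^{q,r}}=\|(s_n(T))\|_{q,r}$, with the value $\infty$ for unbounded $T$, and let $\Sch^q=\Sch^{q,q}$.

All cubes are half open with sides parallel to the axes. A \emph{block} is a Borel set $Z=X\times Y$ such that, for some cube $R$, one of $X,Y$ lies in $R$ and the other is disjoint from $3R$. Define
\begin{equation}\label{BlockNorm}
[k]_Z=\Big(\int_X\Big(\int_Y\frac{\|k(x,y)\|^{p'}}{|x-y|^{dp'}}\,dy\Big)^{\frac p{p'}}dx\Big)^{\frac1p},\qquad
\A(E)=\sup_{\text{blocks }Z\subseteq E\times E}[k]_Z .
\end{equation}
Thus $\A(E)$ is a Muckenhoupt constant with tails, localized to the set $E$. Let $\D$ be the standard dyadic lattice, and for $t\in\{\pm\frac13\}^d$ let
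\[
\D^t=\{2^{-j}([0,1)^d+u+(-1)^jt):j\in\Z,\ u\in\Z^d\}.
\]
A \emph{ring} of $\D^t$ is a set $Q$ or $Q\setminus H$, where $H\subsetneq Q$ are cubes of $\D^t$. The \emph{Muckenhoupt numbers} are
\begin{equation}\label{MuckDef}
\alpha_n=\sup\Big\{\min_{1\le i\le n}\A(\Omega_i):\ \Omega_1,\dots,\Omega_n\text{ are pairwise disjoint rings of some }\D^t\Big\}.
\end{equation}
Every bounded set lies in a cube of $\D^t$, so $\alpha_1=\A(\R^d)$. The smoothness of a kernel is defined after the following theorem, which is our main result.

\begin{thm}\label{Main}
Let $U,V$ be arbitrary $m\times m$ matrix weights, let $B$ be a measurable $m\times m$ matrix function, and regard commutators as operators from $L^p(U)$ to $L^p(V)$. For $1<q<\infty$ and $0<r\le\infty$,
\[
\|[M_B,\RT]\|_{\Sch^{q,r}}\approx\|\alpha\|_{q,r}.
\]
If $T$ is any CZO whose kernel has smoothness $\delta$, then $\|[M_B,T]\|_{\Sch^{q,r}}\lesssim\|\alpha\|_{q,r}$ for $d/\delta<q<\infty$. The constants do not depend on $U$, $V$ or $B$.
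\end{thm}

The proof uses only that \eqref{kdef} is a product $F(x)G(y)$, so we work in the following setting. Let $\mu,\nu$ be positive Radon measures on $\R^d$ and let $k(x,y)=F(x)G(y)$ for Borel matrix functions $F,G$. Let $\gamma>0$, and write $\delta=j+\delta'$ with an integer $j\ge0$ and $0<\delta'\le1$. A $\C^N$ valued function $\kappa(x,y)$, $x\ne y$, is a kernel of \emph{order} $\gamma$ and \emph{smoothness} $\delta$ if
\begin{align*}
|\partial_x^\beta\kappa(x,y)|&\lesssim|x-y|^{-\gamma-|\beta|}&&(|\beta|\le j),\\
|\partial_x^\beta\kappa(x,y)-\partial_x^\beta\kappa(x',y)|&\lesssim|x-x'|^{\delta'}|x-y|^{-\gamma-\delta}&&(|\beta|=j,\ 2|x-x'|\le|x-y|),
\end{align*}
and the same holds in the variable $y$. It is \emph{elliptic} if $|\kappa(x,y)|\gtrsim|x-y|^{-\gamma}$. The kernel of $\RT$ is elliptic of order $d$, the Cauchy kernel $1/(x-y)$ on $\R$ or $\C$ is elliptic of order $1$, and both have every smoothness. We define $[k]_Z$, $\A$ and $\alpha_n$ as before, with $d\nu(x)$, $d\mu(y)$ and $|x-y|^{\gamma p'}$ in \eqref{BlockNorm}.

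Put $K=\kappa\otimes k$. A \emph{test function} is a bounded Borel function vanishing outside one of the sets $\Lambda_j=\{x:|x|+\|F(x)\|+\|G(x)\|\le j\}$. A bounded operator $T$ from (vector valued) $L^p(\mu)$ to $L^p(\nu)$ \emph{has kernel} $K$ if
\[
\ip{Tf}{g}=\iint\ip{K(x,y)f(y)}{g(x)}\,d\mu(y)\,d\nu(x)
\]
for all test functions with supports at positive distance. Implied constants may depend on $d$, the exponents, the sizes of the matrices and the bounds for $\kappa$, but never on $\mu,\nu,F,G$.

\begin{thm}\label{General}
Suppose that $\kappa$ is elliptic and that $\mu,\nu$ have no common atom. Let $\max\{1,d/\delta\}<q<\infty$ and $0<r\le\infty$. There is an operator $T_K\in\Sch^{q,r}$ with kernel $K$ if and only if $\|\alpha\|_{q,r}<\infty$. It is then unique, and $\|T_K\|_{\Sch^{q,r}}\approx\|\alpha\|_{q,r}$.
\end{thm}

In particular, up to constants the norm is the same for all elliptic kernels of a given order, and it is monotone in $\|k(x,y)\|$. Both theorems follow from the next two estimates for individual approximation numbers.

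\begin{lm}\label{LB}
If $\kappa$ is elliptic and $T$ is a bounded operator with kernel $K$, then
\[
\alpha_n\lesssim\frac1n\sum_{j=1}^n s_j(T).
\]
This remains true if arbitrary disjoint Borel sets are allowed in \eqref{MuckDef}.
\end{lm}

\begin{lm}\label{UB}
Let $0<\tau<\delta/d$. If $\sum_j\alpha_j/j<\infty$, then there is a compact operator $T_K$ with kernel $K$ such that
\[
s_n(T_K)\lesssim\sum_{j=1}^\infty\min\{1,j/n\}^{\tau}\,\frac{\alpha_j}{j}.
\]
\end{lm}

For $n=1$ these give $\alpha_1\lesssim\|T_K\|\lesssim\sum_j\alpha_j/j$, so they also provide a sufficient condition for boundedness with no bumps. When $k\equiv1$ and $\kappa$ is the Cauchy kernel, we can remove the restriction $q>1$ and reach the trace class and beyond.

\begin{thm}\label{Cauchy}
Let $p=2$, $k\equiv1$ and $\kappa(x,y)=1/(x-y)$. Let $\mu,\nu$ be Radon measures on $\R$ or on $\C$ with no common atom, and in the second case assume that $\mu$ is carried by a line or a circle. Then the conclusion of Theorem \ref{General} holds for $\Sch^q$ for all $0<q<\infty$.
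\end{thm}

For $p=2$ and $q\ge2$ the criterion has a simpler form. For $P\in\D$ with parent $\hat P$, let
\[
P^\circ=3\hat P\setminus3P,\qquad w_\mu(P)=\frac{\mu(P^\circ)}{\ell(P)^{2\gamma}},\qquad\Gamma_\mu(P)=\sum_{P'\in\D,\ P'\supseteq P}w_\mu(P').
\]

\begin{thm}\label{Series}
In Theorem \ref{General} let $p=2$ and $q\ge2$. Then $\|\alpha\|_{\ell^q}^q\approx\sup\sum_i[k]_{Z_i}^q$, where the supremum is over finite families of pairwise disjoint blocks. If $k\equiv1$, then
\begin{equation}\label{SeriesEq}
\|\alpha\|_{\ell^q}^q\approx\sum_{P\in\D}\nu(P)^{\frac q2}w_\mu(P)\Gamma_\mu(P)^{\frac q2-1}+\sum_{P\in\D}\mu(P)^{\frac q2}w_\nu(P)\Gamma_\nu(P)^{\frac q2-1}.
\end{equation}
\end{thm}

Singular measures arise naturally in model spaces. Let $\Theta$ be a nonconstant inner function on the unit disc, let $K_\Theta=H^2\ominus\Theta H^2$, and let $\sigma_\pm$ be its Clark measures at $\pm1$ (see Section \ref{ModelSection}). In the next statement $p=d=2$ and $\gamma=1$.

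\begin{cor}\label{Model}
a) Let $\eta$ be a finite positive measure on the open disc and let $0<q<\infty$. The embedding $K_\Theta\to L^2(\eta)$ is in $\Sch^q$ if and only if $\alpha\in\ell^q$, where $k\equiv1$, $\mu=\sigma_+$ and $\nu=|1-\Theta|^2\eta$.

b) Let $\Theta(0)=0$, let $A$ be a bounded truncated Toeplitz operator on $K_\Theta$, and define $b$ by \eqref{bdef}. For $1<q<\infty$ and $0<r\le\infty$ we have $\|A\|_{\Sch^{q,r}}\approx\|\alpha\|_{q,r}$, where $k(x,y)=b(x)-b(y)$, $\mu=\sigma_-$ and $\nu=\sigma_+$.
\end{cor}

The Crofoot transform \cite{Sa} reduces the general case of b) to $\Theta(0)=0$.

We close with three remarks. First, the unweighted Schatten theory of commutators is due to Peller \cite{Pe}, Janson and Wolff \cite{JW}, and Rochberg and Semmes \cite{RS}. The weighted results known to us all assume the A${}_2$ condition; see \cite{LLW,LLWW} for two scalar weights and \cite{HQ} for matrix weights. Schatten class embeddings of $K_\Theta$ were studied in \cite{Ba,ALMP}, with complete answers for one-component inner functions, and Schatten class truncated Toeplitz operators were studied in \cite{LR,Be}. We know of no earlier criterion for general $\Theta$ in either problem.

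Second, the criterion cannot be extended to the endpoints. Theorem \ref{General} fails for $q=\infty$ by Nazarov's example \cite{Na}. Theorem \ref{Main} fails for $q=1$: with $d=m=1$, $U=V=1$ and $B(x)=(x+i)^{-1}$, the commutator has rank one, whereas short disjoint intervals in $[0,1]$ show that $\alpha_n\gtrsim1/n$. We do not characterize trace class commutators.

Third, several ingredients are classical. Partitions adapted to a superadditive set function go back to Birman and Solomyak \cite{BS}, and we take dyadic rings from \cite{CDPX}. Counting disjoint sets of large local norm is the method of \cite{EEH} for Hardy operators. Low rank approximation on separated blocks underlies hierarchical matrices \cite{Ha}, and Nazarov and Peller \cite{NP} used it with general measures for divided differences of Lipschitz functions. The series \eqref{SeriesEq} has the shape of a Wolff energy \cite{HW}.

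Section \ref{BoundsSection} contains the proofs of the two lemmas and of Theorems \ref{Main} and \ref{General}. Theorems \ref{Cauchy} and \ref{Series} are proved in Sections \ref{CauchySection} and \ref{SeriesSection}, and Corollary \ref{Model} in Section \ref{ModelSection}.

\section{Lower and upper bounds}\label{BoundsSection}

We will use two simple facts repeatedly. By H\"older's inequality, a kernel dominated by $\unit_Z\|k(x,y)\|\,|x-y|^{-\gamma}$ defines an operator of norm at most $[k]_Z$. Also, if the sets $E_i$ are disjoint, then $\|\sum_i\unit_{E_i}T_i\unit_{E_i}\|\le\sup_i\|T_i\|$.

\subsection{Proof of Lemma \ref{LB}}

We first check that H\"older's inequality can be reversed for kernels of bounded rank. This is a version of the reducing matrix argument in \cite{IPT}.

\begin{lm}\label{Rank}
Let $F_0,G_0$ be bounded matrix functions with bounded support, and let $L$ be the integral operator with kernel $F_0(x)G_0(y)$. Then, with a constant depending only on the sizes of the matrices,
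\[
\Big(\int\Big(\int\|F_0(x)G_0(y)\|^{p'}d\mu(y)\Big)^{\frac p{p'}}d\nu(x)\Big)^{\frac1p}\lesssim\|L\|_{L^p(\mu)\to L^p(\nu)}.
\]
\end{lm}

\begin{proof}
The set $\mathcal K=\{\int G_0f\,d\mu:\|f\|_{L^p(\mu)}\le1\}$ is compact. Choose a basis $(v_i)$ of its span from $\mathcal K$, with determinant of maximal modulus. By Cramer's rule, every element of $\mathcal K$ has coordinates of modulus at most $1$. So for a unit vector $e$,
\[
\|G_0^*F_0(x)^*e\|_{L^{p'}(\mu)}=\sup_{v\in\mathcal K}|\ip{F_0(x)v}{e}|\le\sum_i|F_0(x)v_i|.
\]
Sum over $e$ in the standard basis and use that $\|F_0v_i\|_{L^p(\nu)}\le\|L\|$.
\end{proof}

\begin{lm}\label{Block}
If $\kappa$ is elliptic and $T$ has kernel $K$, then $[k]_{X\times Y}\lesssim\|\unit_XT\unit_Y\|$ for every block $X\times Y$.
\end{lm}

\begin{proof}
By monotone convergence we may assume that $X,Y\subseteq\Lambda_j$, so that $[k]_{X\times Y}<\infty$. Suppose that $X\subseteq R$ and $Y\cap3R=\emptyset$; the other case is symmetric. Divide $R$ into $M^d$ equal cubes. One of them, $S$, with center $x_S$, satisfies $[k]_Z\ge M^{-d}[k]_{X\times Y}$ for $Z=(X\cap S)\times Y$. On $Z$ we have
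\[
|\kappa(x,y)-\kappa(x_S,y)|\lesssim M^{-\min\{\delta,1\}}|x-y|^{-\gamma},\qquad|\kappa(x_S,y)|\gtrsim|x-y|^{-\gamma}.
\]
Lemma \ref{Rank} applies on $Z$ to the kernel $\kappa(x_S,y)\otimes F(x)G(y)$. Hence
\[
\|\unit_{X\cap S}T\unit_Y\|\ge(c-CM^{-\min\{\delta,1\}})[k]_Z,
\]
and it suffices to fix $M$ large.
\end{proof}

Now let $E_1,\dots,E_n$ be disjoint Borel sets with $\A(E_i)>s$. Lemma \ref{Block} gives unit vectors $f_i\in L^p(\mu)$ and $g_i\in L^{p'}(\nu)$, vanishing outside $E_i$, with $\ip{Tf_i}{g_i}\ge cs$. The matrix $\mathbf M=(\ip{Tf_j}{g_i})$ on $\ell^p_n$ is $T$ composed with two contractions, so $s_j(\mathbf M)\le s_j(T)$.

Choose $L_j$ with $\rank L_j<2^j$ and $\|\mathbf M-L_j\|\le s_{2^j}(T)$; thus $L_0=0$. Let $2^h\le n<2^{h+1}$. Since $|\tr L|\le\|L\|\rank L$ for every matrix $L$,
\[
cns\le|\tr\mathbf M|\le\sum_{j<h}|\tr(L_{j+1}-L_j)|+|\tr(\mathbf M-L_h)|\lesssim\sum_{j\le h}2^js_{2^j}(T)\lesssim\sum_{j\le n}s_j(T).
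\]
This proves Lemma \ref{LB}. \qed

\subsection{Proof of Lemma \ref{UB}}

Call $(P,P')$ a \emph{Whitney pair} if $P,P'\in\D$ have equal side length and $P'\subseteq P^\circ$. This relation is symmetric, and the blocks $P\times P'$ partition the complement of the diagonal.

Each coordinate projection of $P\cup P'$ lies in an interval of length $4\ell(P)$. The endpoints of the intervals of length $16\ell(P)$ in the two one dimensional lattices $\D^{\pm1/3}$ are at least $\frac{16}3\ell(P)$ apart. Hence $P\cup P'$ lies in a cube of side $16\ell(P)$ of some $\D^t$. We assign the pair to one such $t$.

Fix $t$ and a finite set $\W$ of pairs assigned to $t$. Let $T_\W$ be the integral operator with kernel $K\sum_{(P,P')\in\W}\unit_{P\times P'}$. It is bounded because $\alpha_1<\infty$. We will estimate $s_n(T_\W)$ uniformly in $\W$, by cutting $T_\W$ along cubes of $\D^t$. The first lemma gives the cost of one cut.

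\begin{lm}\label{Cut}
Let $X,Y\subseteq E$, and suppose that some $R\in\D^t$ contains one of $X,Y$ and is disjoint from the other. Then $s_j(\unit_XT_\W\unit_Y)\lesssim j^{-\delta/d}\A(E)$ for all $j\ge1$.
\end{lm}

\begin{proof}
By symmetry let $X\subseteq R$. Suppose that $(P,P')\in\W$ and that $P\times P'$ meets $X\times Y$. The cube of $\D^t$ of side $16\ell(P)$ containing $P\cup P'$ meets both $R$ and its complement, so it strictly contains $R$. Thus $\ell(P)\ge\ell(R)/8$.

Cover $R$ by at most $9^d$ cubes $S\in\D$ of side $\ell(R)/8$. Each $P$ as above either contains $S$ or misses it. Therefore $\unit_{X\cap S}T_\W\unit_Y$ has kernel $K\unit_Z$, where
\[
Z=(X\cap S)\times\Big(Y\cap\bigcup\{P':(P,P')\in\W,\ P\supseteq S\}\Big).
\]
The second factor misses $3S$, so $Z$ is a block and $[k]_Z\le\A(E)$. This proves the estimate for bounded $j$.

For large $M$, divide $S$ into $M^d$ equal cubes, and on each of them replace $\kappa(\cdot,y)$ by its Taylor polynomial of degree less than $\delta$ at the center. Since $k(x,y)=F(x)G(y)$, the resulting operator has rank $O(M^d)$. The error kernel is dominated by $CM^{-\delta}\unit_Z\|k(x,y)\|\,|x-y|^{-\gamma}$, so the error has norm $O(M^{-\delta}\A(E))$. Summing over $S$ completes the proof.
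\end{proof}

Choose $Q_0\in\D^t$ containing all cubes that occur in $\W$, and a power of two $\ell_0$ smaller than all their side lengths. Let $\mathcal R$ be the finite set of rings formed from cubes of $\D^t$ that lie in $Q_0$ and have side at least $\ell_0$. A cube of side $\ell_0$ is called \emph{terminal}. Note that $\unit_QT_\W\unit_Q=0$ for terminal $Q$.

Write $\bar\alpha_j=\alpha_{2^j}$ for $j\ge0$ and $\bar\alpha_j=\alpha_1$ for $j<0$. For $\Omega\in\mathcal R$ and $j\ge0$, let $N_j(\Omega)$ be the largest number of disjoint nonterminal rings $\Omega'\in\mathcal R$ with $\Omega'\subseteq\Omega$ and $\A(\Omega')>\bar\alpha_j$. By \eqref{MuckDef} we have $N_j(Q_0)<2^j$. Fix an integer $h\ge0$ and $0<\varepsilon\le\frac12$ with $(1-\varepsilon)^2\delta/d\ge\tau$, and define
\[
\Phi(\Omega)=\sum_{j\ge0}2^{-j-\varepsilon|j-h|}N_j(\Omega).
\]
Then $\Phi(Q_0)\lesssim1$ uniformly in $h$, and $\Phi$ vanishes on terminal cubes. Moreover $\sum_i\Phi(\Omega_i)\le\Phi(\Omega)$ whenever the $\Omega_i$ are disjoint and contained in $\Omega$. Finally, for nonterminal $\Omega$ and $j\in\Z$,
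\begin{equation}\label{Light}
\Phi(\Omega)\le2^{-l}\quad\text{and}\quad j+\varepsilon|j-h|<l\qquad\Longrightarrow\qquad\A(\Omega)\le\bar\alpha_j .
\end{equation}
Indeed, for $j\ge0$ the integer $N_j(\Omega)$ must vanish, and for $j<0$ there is nothing to prove.

\begin{lm}\label{Split}
If $\Omega\in\mathcal R$ and $\phi<\Phi(\Omega)\le2\phi$, then $\Omega$ is a disjoint union of at most $2^{d+1}+1$ rings of $\mathcal R$ with $\Phi\le\phi$. For any two of these rings, some cube of $\D^t$ contains one and misses the other.
\end{lm}

\begin{proof}
If $\Omega=Q$ is a cube, choose a minimal cube $R\subseteq Q$ in $\mathcal R$ with $\Phi(R)>\phi$. It is not terminal. Take as pieces the children of $R$ and the ring $Q\setminus R$. The latter has $\Phi\le\Phi(Q)-\Phi(R)<\phi$.

If $\Omega=Q\setminus H$, choose the smallest $R\in\D^t$ with $H\subsetneq R\subseteq Q$ and $\Phi(R\setminus H)>\phi$. Let $R'$ be the child of $R$ containing $H$. Take as pieces $Q\setminus R$, $R'\setminus H$ and the other children of $R$, discarding empty sets. The first two have $\Phi\le\phi$. At most one of the other children has $\Phi>\phi$, and we split it as in the first case. Any two pieces are separated by one of the cubes that were used.
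\end{proof}

Start from the partition $\{Q_0\}$ and an integer $l_0\le0$ with $\Phi(Q_0)\le2^{-l_0}$ and $|l_0|\lesssim1$. At stage $l\ge l_0$ we have a partition of $Q_0$ into rings with $\Phi\le2^{-l}$. Let $\mathcal C_l$ consist of those with $\Phi>2^{-l-1}$, and split these by Lemma \ref{Split} to get the next partition. Superadditivity gives $\#\mathcal C_l\lesssim2^l$.

Since $\mathcal R$ is finite, after finitely many stages every ring $\Omega$ of the partition has $\Phi(\Omega)=0$. Such a ring is either terminal or, by \eqref{Light}, satisfies $\A(\Omega)\le\inf_j\bar\alpha_j=0$. In both cases $\unit_\Omega T_\W\unit_\Omega=0$. Telescoping, we obtain
\[
T_\W=\sum_{l\ge l_0}T_l,\qquad T_l=\sum_{\Omega\in\mathcal C_l}\ \sum_{\Omega'\ne\Omega''}\unit_{\Omega'}T_\W\unit_{\Omega''},
\]
where $\Omega',\Omega''$ run over the pieces of $\Omega$. Each $T_l$ is block diagonal, and Lemma \ref{Cut} applies to each term. So if $\beta_l=\max_{\Omega\in\mathcal C_l}\A(\Omega)$ (with $\beta_l=0$ when $\mathcal C_l$ is empty), then $\|T_l\|\lesssim\beta_l$. More generally, for each $j\ge1$ there is an operator of rank at most $j\,\#\mathcal C_l$ at distance $O(j^{-\delta/d}\beta_l)$ from $T_l$.

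If $l=h+i$ with $i\ge1$, then \eqref{Light} gives $\beta_l\le\bar\alpha_{h+\lfloor i/2\rfloor}$. We approximate these $T_l$ by zero.

If $l=h-i$ with $i\ge0$, put $v=\lfloor i/(1-\varepsilon)\rfloor+1$. Then \eqref{Light} gives $\beta_l\le\bar\alpha_{h-v}$. We approximate $T_l$ using $j=\lceil2^{(1-\varepsilon)i}\rceil$. The rank is $O(2^{h-\varepsilon i})$. Since $i\ge(1-\varepsilon)(v-1)$, the error is $O(2^{-\tau v}\bar\alpha_{h-v})$. Different values of $i$ give different values of $v$.

Adding up, we have approximated $T_\W$ by an operator of rank $O(2^h)$ with error at most a constant times
\[
\sum_{u\ge0}\bar\alpha_{h+u}+\sum_{v\ge1}2^{-\tau v}\bar\alpha_{h-v}\lesssim\sum_{j\ge1}\min\{1,2^{-h}j\}^\tau\frac{\alpha_j}j .
\]
Taking $h=0$ and approximating every $T_l$ by zero gives also $\|T_\W\|\lesssim\sum_j\alpha_j/j$. These two bounds survive summation over the $2^d$ values of $t$. Choosing $2^h\approx n$, we get the estimate of Lemma \ref{UB} for the sum of the operators $T_\W$, uniformly over finite sets of Whitney pairs.

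Now let these sets exhaust all Whitney pairs, and let $T_K$ be the limit in the weak operator topology along a free ultrafilter. Two test functions with separated supports involve only finitely many pairs, so $T_K$ has kernel $K$. Bounded sets of operators of rank less than $n$ are relatively compact in this topology, and their limits have rank less than $n$. Hence the estimate passes to $T_K$. Its right side tends to zero, so $T_K$ is compact. \qed

\subsection{Proof of Theorems \ref{General} and \ref{Main}}

For nonincreasing sequences we have $\|x\|_{q,r}\approx\|(2^{j/q}x_{2^j})_{j\ge0}\|_{\ell^r}$. In these terms, the right sides in Lemmas \ref{LB} and \ref{UB} are dominated by convolutions with geometrically decaying sequences, provided that $q>1$ and $1/\tau<q<\infty$, respectively. Therefore
\begin{equation}\label{Lorentz}
\|\alpha\|_{q,r}\lesssim\|T\|_{\Sch^{q,r}}\quad(q>1),\qquad\|T_K\|_{\Sch^{q,r}}\lesssim\|\alpha\|_{q,r}\quad(d/\delta<q<\infty),
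\end{equation}
where in the first inequality $\kappa$ is elliptic and $T$ is any bounded operator with kernel $K$. Theorem \ref{General} follows from \eqref{Lorentz} and the next lemma.

\begin{lm}\label{Unique}
Let $D$ be a bounded operator with kernel $0$. Then $\unit_XD\unit_Y=0$ for all disjoint Borel sets $X,Y$. Moreover, $D=0$ if $\mu\perp\nu$, or if $D$ is compact and $\mu,\nu$ have no common atom.
\end{lm}

\begin{proof}
The first claim follows from inner regularity, and it settles the case $\mu\perp\nu$. It also shows that $D=\Pi_jD$, where $\Pi_jD=\sum_Q\unit_QD\unit_Q$ and the sum is over the cubes of $\D$ of side $2^{-j}$. The maps $\Pi_j$ are contractive. For a rank one operator $L=\ip{\cdot}{f}g$ we have $\|\Pi_jL\|=\sup_Q\|\unit_Qf\|_{L^{p'}(\mu)}\|\unit_Qg\|_{L^p(\nu)}$, which tends to zero if there is no common atom. A compact $D$ is a norm limit of finite rank operators, so $\|D\|=\|\Pi_jD\|\to0$.
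\end{proof}

To prove Theorem \ref{Main}, take $\mu,\nu$ to be Lebesgue measure and
\[
F=V^{\frac1p}\begin{pmatrix}B&-\mathbf I_m\end{pmatrix},\qquad G=\begin{pmatrix}\mathbf I_m\\B\end{pmatrix}U^{-\frac1p}.
\]
Then $F(x)G(y)$ equals \eqref{kdef}, and $F(x)G(x)=0$. The operator $V^{1/p}[M_B,T]U^{-1/p}$ is defined on test functions by the form
\[
\mathcal B(f,g)=\ip{(T\otimes\mathbf I_{2m})Gf}{F^*g}.
\]
If this form is bounded, the operator has kernel $K$, and for $T=\RT$ the lower bound follows from \eqref{Lorentz}.

For the upper bound it suffices to show that $\mathcal B(f,g)=\ip{T_Kf}{g}$, and we may treat one component of $T$ at a time. On functions supported in $\Lambda=\Lambda_j$, the difference of the two forms is given by a bounded operator on $L^p(\Lambda)$ with kernel $0$. By Lemma \ref{Unique} this operator commutes with indicator functions, so it is multiplication by a bounded matrix function $D(x)$.

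Let $x_0\in\Lambda$ be a Lebesgue point of $\unit_\Lambda$, $\unit_\Lambda F$, $\unit_\Lambda G$ and $\unit_\Lambda D$. Take $f=\unit_{Q\cap\Lambda}e$ and $g=\unit_{Q\cap\Lambda}e'$ for fixed vectors $e,e'$ and cubes $Q$ shrinking to $x_0$. Compactness gives $\ip{T_Kf}{g}=o(|Q|)$. The $L^2$ boundedness of $T$ gives
\[
\mathcal B(f,g)=\ip{T\unit_Q}{\unit_Q}\,\ip{F(x_0)G(x_0)e}{e'}+o(|Q|)=o(|Q|).
\]
Hence $D(x_0)=0$, and the proof is complete. \qed

\section{Lower bound for the Cauchy transform}\label{CauchySection}

This section is devoted to Theorem \ref{Cauchy}. The upper bound is contained in \eqref{Lorentz}, since $\delta$ is arbitrary. It remains to prove the lower bound for $q\le1$. The trace used for Lemma \ref{LB} is too weak in this range, and we replace it by a determinant. We now need the geometry of rings.

\begin{lm}\label{Straddle}
Let $S\in\D^t$. Among pairwise disjoint rings of $\D^t$, at most two meet both $S$ and its complement.
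\end{lm}

\begin{proof}
If $Q$ or $Q\setminus H$ is such a ring, then $Q\supsetneq S$, and $H$ either misses $S$ or lies in one child of $S$. So the ring contains at least half of $S$ in Lebesgue measure.
\end{proof}

\begin{lm}\label{Det}
Let $\Omega_1,\dots,\Omega_n$ be disjoint rings of $\D^t$ in $\R$ or $\C$. Let $x_i,y_i\in\Omega_i$ with $\ell_i=|x_i-y_i|>0$, and suppose that all the $y_i$ lie on one line or circle. There are absolute constants $c_0,c_1>0$ and a set $I$ of $h=\lceil c_0n\rceil$ indices such that
\[
\Big|\det\Big(\frac1{x_i-y_j}\Big)_{i,j\in I}\Big|^2\ge c_1^h\prod_{i\in I}\ell_i^{-2}.
\]
\end{lm}

\begin{proof}
We first show that for every point $z$ and all $0<\ell\le\rho$,
\begin{equation}\label{Packing}
\#\{i:\ell_i\ge\ell,\ \dist(z,\{x_i,y_i\})\le\rho\}\lesssim\rho/\ell .
\end{equation}
A cube of $\D^t$ of diameter less than $\ell$ cannot contain both $x_i$ and $y_i$ if $\ell_i\ge\ell$. So by Lemma \ref{Straddle} it meets $\{x_i,y_i\}$ for at most two such $i$. Applying this with $\rho$ in place of $\ell$, we see that only $O(1)$ of the indices in \eqref{Packing} have $\ell_i\ge\rho$. For the others $|y_i-z|\le2\rho$. The part of the line or circle in this disc is covered by $O(\rho/\ell)$ cubes of diameter less than $\ell$, and \eqref{Packing} follows.

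Number the points so that $\ell_1\ge\dots\ge\ell_n$, and for $i<j$ let $\rho_{ij}=\dist(y_j,\{x_i,y_i\})$. By \eqref{Packing}, for each $j$ there are only $O(1)$ indices $i<j$ with $\rho_{ij}\le8\ell_j$. Coloring the indices one at a time with $O(1)$ colors, we find a set $I$ of $\lceil c_0n\rceil$ indices in which $\rho_{ij}>8\ell_j$ whenever $i<j$. Cauchy's determinant formula can be written as
\[
\det\Big(\frac1{x_i-y_j}\Big)_{i,j\in I}=\prod_{i\in I}\frac1{x_i-y_i}\prod_{\substack{i,j\in I\\i<j}}(1-\chi_{ij}),\qquad\chi_{ij}=\frac{(x_i-y_i)(x_j-y_j)}{(x_i-y_j)(x_j-y_i)}.
\]
For $i<j$ in $I$ we have $|x_j-y_i|\ge\frac12|y_j-y_i|$. The smaller of $|x_i-y_j|$ and $|y_i-y_j|$ is $\rho_{ij}$, and the larger is at least $\frac12\max\{\rho_{ij},\ell_i\}$. Hence
\[
|\chi_{ij}|\le\frac{4\ell_j}{\rho_{ij}}\min\Big\{1,\frac{\ell_i}{\rho_{ij}}\Big\}\le\frac12 .
\]
Fix $j$ and integers $u\ge3$ and $0\le v\le u$. Consider the indices $i<j$ with
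\[
2^u<\rho_{ij}/\ell_j\le2^{u+1}\quad\text{and}\quad2^v\le\min\{\ell_i/\ell_j,2^u\}<2^{v+1}.
\]
By \eqref{Packing} there are $O(2^{u-v})$ of them, and each has $|\chi_{ij}|\lesssim2^{v-2u}$. Therefore $\sum_{i<j}|\chi_{ij}|\lesssim\sum_u(u+1)2^{-u}\lesssim1$ for each $j\in I$. Since $|1-\chi|\ge e^{-2|\chi|}$ for $|\chi|\le\frac12$, the lemma follows.
\end{proof}

Now let $T\in\Sch^q$, $q\le1$, have kernel $1/(x-y)$, and write $s_j=s_j(T)$. Then $T$ is a Hilbert--Schmidt integral operator, whose kernel $K_0$ equals $1/(x-y)$ a.e.\ off the diagonal. Let $e_h$ be the $h$-th elementary symmetric function of the numbers $s_j^2$. It is the squared Hilbert--Schmidt norm of the $h$-th exterior power of $T$ (see \cite{Si}), that is,
\begin{equation}\label{Binet}
e_h=\frac1{(h!)^2}\iint\big|\det(K_0(x_i,y_j))_{i,j=1}^h\big|^2\,d\mu^{\otimes h}(y)\,d\nu^{\otimes h}(x).
\end{equation}

Suppose that $\alpha_n>s$. There are disjoint rings $\Omega_1,\dots,\Omega_n$ and blocks $Z_i\subseteq\Omega_i\times\Omega_i$ on which the finite measure $|x-y|^{-2}d\nu(x)d\mu(y)$ has mass greater than $s^2$. Normalize these $n$ restrictions to probability measures, and let $\mathbb E$ be the expectation with respect to their product.

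Take $h=\lceil c_0n\rceil$. Each set $I$ of $h$ indices gives a region $\prod_{i\in I}Z_i$ in \eqref{Binet}. Permuting the $x$ and $y$ variables separately gives $(h!)^2$ copies of it, and all these regions are disjoint because the rings are. Applying Lemma \ref{Det} to each configuration of points, we get
\[
e_h\ge s^{2h}\,\mathbb E\sum_{\#I=h}\Big|\det\Big(\frac1{x_i-y_j}\Big)_{i,j\in I}\Big|^2\prod_{i\in I}\ell_i^2\ge(c_1s^2)^h .
\]
Now $\prod_j(1+zs_j^2)\ge z^he_h$ for every $z>0$. Taking $z=3/(c_1s^2)$ and passing to logarithms yields
\[
\#\{n:\alpha_n>s\}\lesssim\sum_j\log\big(1+Cs_j^2/s^2\big).
\]
Multiply by $s^{q-1}$ and integrate over $s>0$. Since $0<q<2$, the $j$-th term on the right integrates to a finite constant times $s_j^q$. Hence $\sum_n\alpha_n^q\lesssim\sum_js_j^q$, which proves Theorem \ref{Cauchy}. \qed

\section{Sums over blocks}\label{SeriesSection}

We turn to Theorem \ref{Series}. Let $\Sigma=\sup\sum_i[k]_{Z_i}^q$ be the supremum in its statement. If a block is defined by a cube $R$, cover $R$ by cubes of a prescribed lattice with side in $(\ell(R)/8,\ell(R)/4]$. This shows that every block is a disjoint union of at most $9^d$ blocks defined by cubes of that lattice.

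\subsection{Proof that $\Sigma\approx\|\alpha\|_{\ell^q}^q$}

Suppose that $\alpha\in\ell^q$, and let $Z_i=X_i\times Y_i$ be disjoint blocks. By Lemma \ref{Block} there are unit vectors $f_i,g_i$, vanishing outside $Y_i,X_i$ respectively, with $|\ip{T_Kf_i}{g_i}|\gtrsim[k]_{Z_i}$. The operators $\ip{\cdot}{f_i}g_i$ are orthonormal in $\Sch^2$. So the map $L\mapsto(\ip{Lf_i}{g_i})_i$ is a contraction from $\Sch^2$ to $\ell^2$, and also from the compact operators to $\ell^\infty$. Complex interpolation and Theorem \ref{General} give $\Sigma\lesssim\|T_K\|_{\Sch^q}^q\lesssim\|\alpha\|_{\ell^q}^q$.

Conversely, let $\Sigma<\infty$ and fix $t$. We construct partitions of $\R^d$, starting from $\{\R^d\}$. At step $n$, pick a member $E$ with the largest value of $\A$, and call this value $b_n$. Choose a block $Z_n\subseteq E\times E$, defined by a cube $S_n\in\D^t$, with $[k]_{Z_n}\gtrsim b_n$. Then replace $E$ by $E\cap S_n$ and $E\setminus S_n$. The blocks $Z_n$ are pairwise disjoint, so $\sum_nb_n^q\lesssim\Sigma$.

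By Lemma \ref{Straddle}, among any $2n-1$ disjoint rings of $\D^t$ there is one that is not cut by any of $S_1,\dots,S_{n-1}$. This ring lies in a single member of the partition at step $n$, so it has $\A\le b_n$. Thus $\alpha_{2n-1}$ is at most the maximum of $b_n$ over the $2^d$ lattices, and $\sum_n\alpha_n^q\lesssim\Sigma$.

\subsection{Proof of \eqref{SeriesEq}}

Let $k\equiv1$ and $u=q/2$, and let $\mathcal E$ be the first series in \eqref{SeriesEq}. Consider a block $X\times Y$ with $X\subseteq R\in\D$ and $Y\cap3R=\emptyset$. The sets $P^\circ$, $P\supseteq R$, partition the complement of $3R$. So with $y_P=\mu(Y\cap P^\circ)/\ell(P)^{2\gamma}$,
\begin{equation}\label{ScalarBlock}
[1]_{X\times Y}^2\approx\nu(X)\sum_{P\supseteq R}y_P .
\end{equation}
Telescoping gives $(\sum_{P\supseteq R}y_P)^u\le u\sum_{P\supseteq R}y_P(\sum_{P'\supseteq P}y_{P'})^{u-1}$. Therefore
\[
[1]_{X\times Y}^q\lesssim\sum_{P\supseteq R}\frac{\nu(X\cap P)\,\mu(Y\cap P^\circ)}{\ell(P)^{2\gamma}}\big(\nu(P)\Gamma_\mu(P)\big)^{u-1}.
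\]
The sum of the right side over disjoint blocks is at most $\mathcal E$. Blocks of the other type are controlled by the second series, so $\Sigma$ is at most a constant times the right side of \eqref{SeriesEq}.

By symmetry, it remains to show that $\mathcal E\lesssim\Sigma$. For $u=1$ we use the disjoint blocks $P\times P^\circ$. Let $u>1$, and say that $P\in\D$ has \emph{level} $j$ if $2^j\le\nu(P)<2^{j+1}$. A cube of level $j$ cannot contain two disjoint cubes of level $j$. So the cubes of level $j$ split into totally ordered \emph{chains}, and cubes from different chains of the same level are disjoint. For a chain $\ch$ of level $j$, put
\[
A_\ch=2^j\sum_{P\in\ch}w_\mu(P).
\]
A finite part of $\ch$ with smallest cube $R$ defines the block $R\times\bigcup P^\circ$, where $P$ runs over this part. Blocks from different chains are disjoint, because the sets $P\times P^\circ$ are. Hence \eqref{ScalarBlock} gives $\sum_\ch A_\ch^u\lesssim\Sigma$.

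Let $\ch$ have level $j$ and let $i\ge0$. The ancestors of level $j+i$ of the cubes of $\ch$ belong to a single chain, which we call $\ch^{(i)}$; we set $A_{\ch^{(i)}}=0$ if there are none. Comparing masses shows that a given chain equals $\ch^{(i)}$ for at most $2^{i+1}$ chains $\ch$. For $P\in\ch$ we have $\nu(P)\Gamma_\mu(P)\le2\sum_{i\ge0}2^{-i}A_{\ch^{(i)}}$. By the inequalities of H\"older and Minkowski,
\[
\mathcal E\lesssim\sum_\ch A_\ch\Big(\sum_{i\ge0}2^{-i}A_{\ch^{(i)}}\Big)^{u-1}\le\Big(\sum_{i\ge0}2^{-i}2^{\frac{i+1}u}\Big)^{u-1}\sum_\ch A_\ch^u\lesssim\Sigma .
\]
This proves Theorem \ref{Series}. \qed

\section{Model spaces}\label{ModelSection}

The Clark measures $\sigma_\pm$ are the measures on the unit circle whose Poisson integrals are $(1-|\Theta|^2)/|1\mp\Theta|^2$. We use the following facts from \cite{Cl} (see also \cite{GMR}). The two measures are mutually singular, and
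\begin{equation}\label{Clark}
\V_\pm f(x)=(1\mp\Theta(x))\int\frac{f(y)}{1-x\bar y}\,d\sigma_\pm(y)
\end{equation}
is a unitary operator from $L^2(\sigma_\pm)$ onto $K_\Theta$. Write $f\otimes g=\ip{\cdot}{g}f$, and let $S_\Theta$ be the compression of the shift to $K_\Theta$. If $\Theta(0)=0$ and $e=\Theta/z$, then $\V_\pm1=1$, and $\V_\pm$ carries multiplication by the independent variable to $U_\pm=S_\Theta\pm1\otimes e$.

\begin{proof}[Proof of Corollary \ref{Model}]
We have $(1-x\bar y)^{-1}=-y/(x-y)$ for $|y|=1$. So by \eqref{Clark}, the embedding in a) agrees, up to unitary factors, with the Cauchy integral acting from $L^2(\sigma_+)$ to $L^2(\nu)$. Any bounded operator with kernel $1/(x-y)$ between these spaces equals this integral on compact subsets of the disc, and hence $\nu$-a.e. Thus a) follows from Theorem \ref{Cauchy}.

For b), Sarason's theorem \cite[Theorem 4.1]{Sa} says that a bounded operator $A$ is a truncated Toeplitz operator exactly when $A-S_\Theta AS_\Theta^*=\psi_0\otimes1+1\otimes\chi_0$ for some $\psi_0,\chi_0\in K_\Theta$, in which case $\psi_0+\overline{\chi_0}$ is a symbol of $A$. Expanding $U_+AU_-^*$ gives
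\[
A-U_+AU_-^*=\psi\otimes1+1\otimes\chi,\qquad\psi=\psi_0+S_\Theta Ae+\ip{Ae}{e},\quad\chi=\chi_0-S_\Theta A^*e .
\]
Since $\sigma_+\perp\sigma_-$, we can choose a Borel function $b$ such that
\begin{equation}\label{bdef}
b=\V_+^*\psi\quad\sigma_+\text{-a.e.},\qquad b=-\overline{\V_-^*\chi}\quad\sigma_-\text{-a.e.}
\end{equation}
The operator $T=\V_+^*A\V_-$ then satisfies $T-M_xTM_y^*=L$, where $L$ is the integral operator with kernel $b(x)-b(y)$.

Compress this equation to two disjoint compact subsets of the circle. The multiplication operators $M_x$ and $M_y$ then have disjoint spectra, so the equation has only one bounded solution, by the Sylvester--Rosenblum theorem. The integral operator with kernel $(b(x)-b(y))/(1-x\bar y)$ is a solution. Hence $-TM_y^*$ has kernel $(b(x)-b(y))/(x-y)$. By Lemma \ref{Unique} it is the only bounded operator with this kernel, and b) follows from Theorem \ref{General}.
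\end{proof}

\end{document}
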